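\documentclass{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\cal B}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\st}[1]{\par\vspace{.15cm}{\bf \underline{#1}}}
\newcommand{\sect}[1]{\par\vspace{.5cm}{\noindent\bf #1}\par\vspace{.15cm}}
\newcommand{\gap}{\par\vspace{.15cm}}

\begin{document}
\begin{center}
\large
ON FINITELY GENERATED SUBGROUPS OF HYPERBOLIC GROUPS AND THE FIRST $L^2$-BETTI NUMBER
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Quasiconvex subgroups of a hyperbolic group behave well under intersections and products, while arbitrary finitely generated subgroups do not. We determine where the difference can arise in a torsion-free sofic (for example, residually finite) hyperbolic group. Every finitely generated subgroup is quasiconvex relative to the maximal non-cyclic subgroups with zero first $L^2$-Betti number. The latter are quasiconvex, form finitely many conjugacy classes, and carry all the $L^2$-homology of the group above degree one. If there are none, every finitely generated subgroup is quasiconvex.
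\end{abstract}

\sect{0. Introduction}

Let $G$ be a hyperbolic group with a finite generating set $\cal A$, and let $\Gamma=\Gamma(G,{\cal A})$ be the corresponding Cayley graph. A subgroup $H$ is {\it quasiconvex} if the geodesics with both ends in $H$ stay within a bounded distance of $H$. If this holds for all finitely generated subgroups, $G$ is called {\it locally quasiconvex}.

Short [29] proved that an intersection of two quasiconvex subgroups is quasiconvex. Minasyan [22] proved that an intersection of products of quasiconvex subgroups is a finite union of such products, and showed by means of Rips' construction [27] that finite generation cannot replace quasiconvexity. The group in his example has an infinite finitely generated normal subgroup of infinite index, so its first $L^2$-Betti number $\bb$ is zero [14]. The same is true of fibered hyperbolic $3$-manifolds. We show that for sofic groups this vanishing is behind every failure of quasiconvexity.

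\gap{\bf Definition :} a subgroup $P$ of a torsion-free hyperbolic group will be called {\it rigid} if $P$ is not cyclic and $\bb(P)=0$. (The trivial group counts as cyclic.)

\gap The main result is part (b) of the following statement.

\st{Theorem 1.} Let $G$ be a non-cyclic torsion-free sofic hyperbolic group.

(a) Each rigid subgroup of $G$ lies in a unique maximal one. Maximal rigid subgroups are quasiconvex, malnormal and one-ended, and they form finitely many conjugacy classes. The group $G$ is hyperbolic relative to a set $\Pp=\{P_1,\dots,P_n\}$, $n\ge 0$, of representatives of these classes.

(b) Every finitely generated subgroup of $G$ is quasiconvex relative to $\Pp$.

\gap The subgroups $P_i$ are proper exactly when $\bb(G)>0$, for instance when $G$ has deficiency at least $2$.

\st{Corollary 1.} In the notation of Theorem 1, a finitely generated subgroup $H\le G$ is quasiconvex if and only if $H\cap P$ is quasiconvex for every maximal rigid subgroup $P$. Hence the theorem of [22] on intersections of products applies to all such subgroups $H$.

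\gap Recall that a group is {\it Howson} if any two finitely generated subgroups have a finitely generated intersection, and {\it coherent} if its finitely generated subgroups are finitely presented.

\st{Corollary 2.} In the notation of Theorem 1, $G$ is locally quasiconvex (respectively Howson, coherent) if and only if each $P_i$ is.

\gap The family $\Pp$ cannot be made smaller in general. If $G$ is virtually compact special, then each $P_i$ has a subgroup of finite index that maps onto $\Z$ with finitely generated kernel [1], [18], and this kernel is not quasiconvex.

Outside its rigid subgroups, $G$ turns out to be two-dimensional.

\st{Theorem 2.} In the notation of Theorem 1, the pair $(G,\Pp)$ has cohomological dimension at most $2$, and
$$b_k^{(2)}(G)=\sum_{i=1}^n b_k^{(2)}(P_i)\quad (k\ge 2),\qquad\quad \bb(G)=\sum_{i=1}^n\chi(P_i)-\chi(G).$$

\st{Corollary 3.} Let $G$ be a torsion-free sofic hyperbolic group in which every non-cyclic quasiconvex subgroup has positive first $L^2$-Betti number. Then $G$ is locally quasiconvex, has cohomological dimension at most $2$, and each of its non-trivial finitely generated subgroups maps onto $\Z$.

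\gap Whyte asked whether all infinite index subgroups of a one-ended hyperbolic group, other than a virtual surface group, can be free [2]. Wilton [31] ruled this out for cubulated groups. Our results extend his answer.

\st{Corollary 4.} Let $G$ be a one-ended torsion-free sofic hyperbolic group with $\bb(G)>0$. Then $G$ is a surface group or has a one-ended quasiconvex subgroup of infinite index.

\gap Statements like Theorem 1(b) were known for particular classes of groups: by Thurston for geometrically finite Kleinian groups of infinite covolume [23], by Dahmani for limit groups [12], by McCammond and Wise under small cancellation conditions [21], and by Bigdely and Wise for certain graphs of groups [5]. The closest is Linton's theorem [19] that finitely generated mapping tori of free groups are locally quasiconvex relative to a canonical family of subgroups. These proofs use a presentation, a splitting or a $3$-manifold. None of them is available here.

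We work instead with functions of finite energy on $G$. Identify two points of $\partial G$ if no such function, continuous up to the boundary, distinguishes them, and call the quotient space $M$. This is the case $p=2$ of a construction studied by Bourdon and Kleiner [7]. The first step holds in every hyperbolic group.

\st{Theorem 3.} Let $G$ be a non-elementary hyperbolic group and $H$ a finitely generated subgroup with limit set $\Lambda(H)\subseteq\partial G$. For any disjoint closed sets $K,L\subset M$ there are only finitely many cosets $gH$ such that the image of $g\Lambda(H)$ in $M$ meets both $K$ and $L$.

\gap This was suggested by the theorem of Bishop and Jones [6] that the limit set of a geometrically infinite finitely generated Kleinian group has dimension $2$. Our proof is a count of von Neumann dimensions.

The second step identifies $M$ with the Bowditch boundary of $(G,\Pp)$. That rigid subgroups generate malnormal ones is an idea of Peterson and Thom [26]; what we need is their quasiconvexity. It comes from a discreteness statement (Lemma 4.1), which uses the determinant inequality of Elek and Szab\'o [13] and the Atiyah conjecture for hyperbolic groups, recently proved by Bunina, Miasnikov and Muliarchyk [11].

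There are two limitations. Soficity is used only in Lemma 4.1, but we could not remove it: non-sofic hyperbolic groups exist [28], and the determinant inequality fails for some groups [24]. Also, Theorem 1 gives no information when $G$ itself is rigid. In particular we do not decide whether a rigid hyperbolic group can be locally quasiconvex.

\sect{1. Preliminary information}

From now on $G$ is a non-elementary hyperbolic group. The graph $\Gamma$ has edge set $E=G\times{\cal A}$, the edge $(x,a)$ going from $x$ to $xa$. We write $d$ for its metric, $|g|=d(1,g)$, and $(x|y)_w$ for the Gromov product. Fix $\delta$ so large that

\noindent $1^\circ.$ $(x|y)_w\ge\min\{(x|z)_w,(y|z)_w\}-\delta$ for all $x,y,z,w\in\Gamma$;

\noindent $2^\circ.$ any geodesic from $x$ to $y$ passes within $(x|y)_w+\delta$ of $w$;

\noindent $3^\circ.$ if $w$ is a vertex of a geodesic closest to $1$, then $(1|z)_w\le\delta$ for all vertices $z$ of this geodesic.

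\gap For small $\varepsilon>0$ the length element $e^{-\varepsilon|p|}ds$ defines a metric $\varrho$ on $\Gamma$ whose completion is the usual compactification $\bar\Gamma=\Gamma\cup\partial G$ (see [8; Ch. 4]). We fix such an $\varepsilon$. Diameters of subsets of $\bar\Gamma$ always refer to $\varrho$.

\st{Remark 1.} The endpoints of the geodesics that start at $1$ and pass through a vertex $p$ form a set of diameter at most $2\varepsilon^{-1}e^{-\varepsilon|p|}$. By compactness, for each $R$ there is $c>0$ such that $\varrho(x,y)\ge c$ whenever distinct $x,y\in G\cup\partial G$ are joined by a geodesic passing within $R$ of $1$.

\gap For $w\in G$ and $\Delta\ge0$ define the {\it shadow}
$${\cal O}_\Delta(w)=\{z\in G~|~(1|z)_w\le\Delta\}.$$
Its diameter tends to $0$ as $|w|\to\infty$. If $\Delta$ is large and $w$ lies on a ray from $1$ to $\xi\in\partial G$, then ${\cal O}_\Delta(w)$ contains all vertices of some neighborhood of $\xi$. The set $w^{-1}{\cal O}_0(w)$ is the {\it cone type} of $w$.

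\st{Lemma 1.1.} (Cannon; see [10; III.$\Gamma$.2.18]) There are finitely many cone types.

\gap We use von Neumann dimension and the Fuglede--Kadison determinant as in [20]. Our Hilbert spaces are real; complexification changes neither invariant. For a bounded $G$-equivariant operator $T$ between finite-dimensional Hilbert modules put $\|T\|_2^2=\operatorname{tr}(T^*T)$. If the domain is $\ell^2(G)^k$, this is the sum of the squared norms of the images of the $k$ standard generators. The {\it rank} of $T$ is the dimension of the closure of its image.

\st{Lemma 1.2.} ([20; 3.14]) If $T_1$ has dense image and $T_2$ is injective, then
$$\det(T_2T_1)=\det T_1\cdot\det T_2,\qquad \det\begin{pmatrix}T_1&T_3\\0&T_2\end{pmatrix}=\det T_1\cdot\det T_2$$
whenever the operators on the left are defined.

\st{Lemma 1.3.} ([13]) If $G$ is sofic, every operator $\ell^2(G)^k\to\ell^2(G)^l$ given by a matrix over $\Z G$ has determinant at least $1$.

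\st{Lemma 1.4.} ([11; Theorem A]) If $G$ is torsion-free and hyperbolic, every such operator has integer rank.

\st{Lemma 1.5.} ([26; Cor. 2.4]) If $F$ is a countable non-amenable group with $\bb(F)=0$, then $H^1(F,\ell^2(F))=0$.

\gap We also need the following facts about relative hyperbolicity.

\st{Lemma 1.6.} Let $\Pp$ be a finite malnormal family of infinite quasiconvex subgroups of $G$.

(a) ([9; 7.11], [30]) $G$ is hyperbolic relative to $\Pp$. The Bowditch boundary of the pair is obtained from $\partial G$ by shrinking each set $g\Lambda(P)$, $P\in\Pp$, to a point.

(b) ([15]) A subgroup $H$ is quasiconvex relative to $\Pp$ if and only if, for any two disjoint closed subsets of the Bowditch boundary, only finitely many cosets $gH$ translate the limit set of $H$ to a set meeting both.

(c) ([16; Theorems 1.2, 1.4], [25; 2.29]) An intersection of two relatively quasiconvex subgroups is relatively quasiconvex. A relatively quasiconvex subgroup $H$ is hyperbolic relative to finitely many subgroups, which represent the $H$-conjugacy classes of infinite intersections $H\cap gPg^{-1}$. If $H$ is finitely generated, then so are these intersections; if moreover they are undistorted in $G$, then so is $H$.

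\sect{2. Functions of finite energy}

A function $f:G\to\R$ is extended linearly over the edges, and $\nabla f(x,a)=f(xa)-f(x)$. We say that $f$ has {\it finite energy} if $\nabla f\in\ell^2(E)$. The gradients of such functions form a closed $G$-invariant subspace $\Hh\subseteq\ell^2(E)$. The number $\bb(G)$ is the dimension of the orthogonal complement in $\Hh$ of the gradients of finitely supported functions.

Let $\cal C$ be the set of functions of finite energy that extend continuously to $\bar\Gamma$. Write $\osc(f,S)=\sup_Sf-\inf_Sf$.

\gap{\bf Definition :} $\B$ is the set of functions $f:G\to\R$ such that
$$\sum_{w\in G}\osc\bigl(f,{\cal O}_\Delta(w)\bigr)^2<\infty\quad\mbox{for every }\Delta\ge0.$$
Two points of $\partial G$ are in the same {\it class} if every $f\in\B$ takes equal values at them.

\gap This makes sense because $\B\subseteq{\cal C}$, by the properties of shadows listed above. The set $\B$ is a $G$-invariant algebra. It contains the constants and the finitely supported functions, and it is closed under composition with Lipschitz functions. The classes are closed and are permuted by $G$. A class is {\it non-trivial} if it has more than one point.

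\st{Lemma 2.1.} For each $c>0$ there is $A_1$ with the following property. Let $K\subseteq\bar\Gamma$ be compact and connected, of diameter at least $c$. Then there are a probability measure $\mu$ on $K$ and a vector $\theta=\sum_{m\ge0}\theta_m\in\ell^2(E)$ such that

(a) $\|\theta_m\|\le A_1e^{-\varepsilon m/2}$;

(b) each edge in the support of $\theta_m$ has an endpoint $p$ with $|p|=m$ lying on a geodesic from $1$ to a point of $K$;

(c) $\int f\,d\mu-f(1)=\langle\theta,\nabla f\rangle$ for all $f\in{\cal C}$, and for all $f$ of finite energy if $K\subset\Gamma$.

\gap{\it Proof.} Choose $k_0\in K$ so that $\varrho(k_0,K)\supseteq[0,c]$. The geodesics from $1$ to points of $K$ form a compact space, on which $\varrho(k_0,\mbox{endpoint})$ is a continuous function. Hence there is a random geodesic for which this function is uniformly distributed on $[0,c]$. Let $\mu$ be the law of its endpoint. A set of diameter $s$ has $\mu$-measure at most $s/c$.

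Let $\theta_m$ be the expectation of the $1$-chain traversed by the geodesic between the times $m$ and $m+1$. Then (b) holds, and $\sum_e|\theta_m(e)|\le1$. By Remark 1, $\max_e|\theta_m(e)|$ is at most a constant multiple of $e^{-\varepsilon m}$. These two bounds give (a). Finally, $\sum_{m<N}\langle\theta_m,\nabla f\rangle$ is the expected increment of $f$ up to the time $N$, and (c) follows as $N\to\infty$. $\square$

\gap For $x,y\in G$ let $r(x,y)$ be the orthogonal projection to $\Hh$ of any path from $x$ to $y$. Thus
$$\langle r(x,y),\nabla f\rangle=f(y)-f(x)$$
for all $f$ of finite energy, and the vectors $r(x,y)$ span a dense subspace of $\Hh$. The next proof is a discrete form of Lebesgue's classical argument for the continuity of monotone functions of finite energy.

\st{Lemma 2.2.} If $\nabla u=r(x,y)$, then $u\in\B$. In particular, $\nabla\B$ is dense in $\Hh$.

\gap{\it Proof.} The function $u$ minimizes $\frac12\|\nabla f\|^2-f(y)+f(x)$. Let $z\in G$ and $t<u(z)$. The component of $z$ in the subgraph spanned by $\{u>t\}$ contains $y$, since otherwise replacing $u$ by $t$ on this component would strictly decrease the functional. Similarly, for $t>u(z)$ the component of $z$ in $\{u<t\}$ contains $x$. In particular, $u$ is bounded.

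Fix $\Delta$ and put $\Delta_1=\Delta+\delta+2$. It suffices to sum over $w$ with $|w|>\Delta_1+|x|+|y|$. For these, $(1|x)_w$ and $(1|y)_w$ exceed $\Delta_1$.

Let $z\in{\cal O}_\Delta(w)$ and $t<u(z)$. Follow a path in $\{u>t\}$ from $z$ towards $y$, and stop at the first vertex $z'$ with $(1|z')_w>\Delta+\delta$. Call this path $K$. By $1^\circ$ we have $(z|z')_w\le\Delta+\delta$. So, by Remark 1, the diameter of $w^{-1}K$ is bounded below in terms of $\Delta$. Every point $p$ on a geodesic from $w$ to $k\in K$ satisfies $(1|p)_w\le(1|k)_w\le\Delta_1$.

Let $E(w,m)$ be the set of edges having an endpoint $p$ with $d(w,p)=m$ and $(1|p)_w\le\Delta_1$. Lemma 2.1, applied to $w^{-1}K$, gives
$$t-u(w)\le A_1\sum_m e^{-\varepsilon m/2}\,\bigl\|\nabla u|_{E(w,m)}\bigr\|.$$
Letting $t\to u(z)$, and arguing symmetrically with $x$, we get the same bound for $|u(z)-u(w)|$. By the Cauchy--Schwarz inequality,
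$$\osc\bigl(u,{\cal O}_\Delta(w)\bigr)^2\le A_2\sum_m e^{-\varepsilon m/2}\sum_{e\in E(w,m)}|\nabla u(e)|^2,$$
where $A_2$ does not depend on $w$. For given $e$ and $m$, the number of $w$ with $e\in E(w,m)$ is uniformly bounded. Indeed, by $2^\circ$ such a $w$ is within $\Delta_1+\delta$ of a fixed geodesic from $1$ to an endpoint $p$ of $e$, and $d(w,p)=m$. Summing over $w$ finishes the proof. $\square$

\st{Remark 2.} If $C$ is a class and $L\subset G\cup\partial G$ is a compact set disjoint from $C$, then some $\psi\in\B$, $0\le\psi\le1$, equals $0$ on $L$ and $1$ near $C$.

\gap Indeed, for each $z\in L$ some function from $\B$ vanishes on $C$ but not at $z$. A finite sum of squares of such functions is positive on $L$, and it remains to compose it with a suitable Lipschitz function.

\st{Lemma 2.3.} Every class is connected. For a non-trivial class $C$ and $x\in G$ there is a unique vector $r(x,C)\in\Hh$ such that every $f\in{\cal C}$ is constant on $C$ and satisfies
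$$\langle r(x,C),\nabla f\rangle=f(C)-f(x).$$
For each $c>0$, the vectors $r(1,C)$, where $C$ runs over the classes of diameter at least $c$, form a precompact subset of $\Hh$.

\gap{\it Proof.} Suppose that $C$ is covered by two open sets $U,V\subset\bar\Gamma$ with disjoint closures, and meets both. Remark 2 gives $\psi\in\B$ equal to $1$ on $C$ and to $0$ at the vertices outside $U\cup V$. Let $f=\psi$ on $U\cap G$ and $f=0$ at all other vertices. If $|w|$ is large, then ${\cal O}_\Delta(w)$ misses $U$ or $V$, so $f$ coincides on it with $0$ or with $\psi$. Hence $f\in\B$. But $f$ is not constant on $C$, a contradiction.

Let $C$ be non-trivial. Apply Lemma 2.1 to a non-degenerate subcontinuum $K\subseteq C$, and let $r(1,C)$ be the projection of $\theta$ to $\Hh$. The required identity holds for $f\in\B$, so by Lemma 2.2 this vector does not depend on $K$. Therefore, for $f\in{\cal C}$, the number $\int f\,d\mu=f(1)+\langle r(1,C),\nabla f\rangle$ does not depend on $K$ either. Each point of $C$ lies in arbitrarily small non-degenerate subcontinua, so $f$ is constant on $C$. Put $r(x,C)=r(x,1)+r(1,C)$.

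Precompactness follows from parts (a) and (b) of Lemma 2.1 with $K=C$. $\square$

\gap Thus $\B$ and $\cal C$ define the same classes, and the space $M$ from the introduction is the set of classes. It is compact and metrizable. By the Stone--Weierstrass theorem, $\B$ induces a dense algebra of continuous functions on $M$.

\st{Lemma 2.4.} (a) If $\partial G$ is a single class, then $\bb(G)=0$.

(b) If $F\le G$ is non-amenable and $\bb(F)=0$, then $\Lambda(F)$ lies in one class.

\gap{\it Proof.} (a) Up to a constant, each $f\in\B$ tends to $0$ at infinity. The functions $\operatorname{sign}(f)\max\{|f|-t,0\}$ are finitely supported, and their gradients converge to $\nabla f$ as $t\to0$. Now use Lemma 2.2.

(b) For $f\in\B$, the map sending $g\in F$ to the function $x\mapsto f(xg)-f(x)$ on $F$ is a cocycle with values in $\ell^2(F)$. By Lemma 1.5, $f|_F$ is the sum of a constant and an element of $\ell^2(F)$. So $f$ is constant on $\Lambda(F)$. $\square$

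\sect{3. Finitely generated subgroups}

Theorem 3 will follow from

\st{Theorem $3'$.} Let $H\le G$ be finitely generated and $f\in\B$. Then $\osc(f,x^{-1}H)\to0$ as $d(x,H)\to\infty$.

\gap Indeed, given $K$ and $L$, choose $f\in\B$ with $f\le0$ on $K$ and $f\ge1$ on $L$. If the image of $g\Lambda(H)$ meets both sets, then $\osc(f,gH)\ge1$. So $d(1,gH)=d(g^{-1},H)$ is bounded, and this leaves finitely many cosets.

We first show that a shortest path to $H$ in a given direction projects to $H\backslash\Gamma$ with bounded multiplicity. Let $N$ be the number of cone types.

\st{Lemma 3.1.} Let $x,y\in G$, $|y|=D$, and let $z$ be a shortest element of $x^{-1}H\cap{\cal O}_0(y)$. Let $1=z_0,z_1,\dots,z_l=z$ be a geodesic with $z_D=y$. Then each coset $Hg$ contains at most $D+N$ of the vertices $xz_s$.

\gap{\it Proof.} Otherwise there are $D\le s<t$ such that $Hxz_s=Hxz_t$ and $z_s,z_t$ have the same cone type. Then $z'=z_sz_t^{-1}z_l$ has length $l-t+s<l$ and lies in ${\cal O}_0(z_s)\subseteq{\cal O}_0(y)$. Also $xz'=(xz_s)(xz_t)^{-1}(xz_l)\in H$. This contradicts the choice of $z$. $\square$

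\gap{\it Proof} of Theorem $3'$. Suppose that $d(x_i,H)\to\infty$ and $\osc(f,x_i^{-1}H)>3c>0$ for all $i$. Choose $D$ so that $\osc(f,{\cal O}_0(y))<c$ whenever $|y|=D$. We may assume that $d(x_i,H)>D$ for all $i$.

Take two elements of $x_i^{-1}H$ at which the values of $f$ differ by more than $3c$. Each lies in some ${\cal O}_0(y)$ with $|y|=D$; replace it by a shortest element of $x_i^{-1}H\cap{\cal O}_0(y)$. We obtain $h_i,h_i'\in H$ with
$$f(x_i^{-1}h_i)-f(x_i^{-1}h_i')>c.\leqno(1)$$
By Lemma 3.1, there are geodesics $\sigma_i,\sigma_i'$ from $x_i$ to $h_i,h_i'$, each having at most $D+N$ vertices in any coset $Hg$. Define functions on $H$ by
$$v_{ij}(\gamma)=f(x_i^{-1}\gamma h_j)-f(x_i^{-1}\gamma h_j').$$

{\bf a)} {\it The norms $\|v_{ij}\|$ in $\ell^2(H)$ are bounded by a constant $A_3$.}

For $\gamma\in H$ let $w(\gamma)$ be a vertex of $x_i^{-1}\gamma\sigma_j$ closest to $1$. By $3^\circ$, both ends of this geodesic lie in ${\cal O}_\delta(w(\gamma))$. If $w(\gamma)=w$, then $\gamma^{-1}x_iw$ is a vertex of $\sigma_j$ in the coset $Hx_iw$. Hence each $w$ arises from at most $D+N$ elements $\gamma$, and
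$$\sum_{\gamma\in H}\bigl|f(x_i^{-1}\gamma h_j)-f(x_i^{-1}\gamma x_j)\bigr|^2\le(D+N)\sum_{w\in G}\osc\bigl(f,{\cal O}_\delta(w)\bigr)^2.$$
The same holds for $h_j'$, and the claim follows.

\gap{\bf b)} {\it For fixed $j$ we have $\|v_{ij}\|\to0$ as $i\to\infty$.}

Fix a path from $h_j'$ to $h_j$. Then $v_{ij}(\gamma)$ is a signed sum of the numbers $\nabla f(x_i^{-1}\gamma e)$ over the edges $e$ of this path. For fixed $e$, the edges $x_i^{-1}\gamma e$, $\gamma\in H$, are distinct, and their distance from $1$ is at least $d(x_i,H)$ minus a constant. Since $\nabla f\in\ell^2(E)$, the claim follows.

\gap Passing to a subsequence, assume that $\|v_{ij}\|\le4^{-i}$ for all $j<i$. Fix $k$, and for $1\le i\le k$ set
$$v_i=\bigl(2^{i-j}v_{ij}\bigr)_{j=1}^k\in\ell^2(H)^k.$$
Then $\|v_i\|^2\le2A_3^2+1$. If $e_1,\dots,e_k$ are the standard generators of $\ell^2(H)^k$, then $\langle v_i,e_i\rangle>c$ by (1).

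Let $s_1,\dots,s_q$ generate $H$. Writing $h_j,h_j'$ as words in them, we get a bounded $H$-equivariant operator $\Phi:\ell^2(H)^q\to\ell^2(H)^k$ that sends $\bigl(u(\gamma s_l)-u(\gamma)\bigr)_l$ to $\bigl(2^{-j}(u(\gamma h_j)-u(\gamma h_j'))\bigr)_j$ for every function $u$ of finite energy on $H$. Taking $u(\gamma)=2^if(x_i^{-1}\gamma)$ shows that $v_i$ is in the image of $\Phi$.

Let $\Pi$ be the projection onto the closure of this image. Its dimension over $H$ is at most $q$, and $c<\langle v_i,\Pi e_i\rangle\le\|v_i\|\,\|\Pi e_i\|$. Therefore
$$q\ge\sum_{i=1}^k\|\Pi e_i\|^2\ge\frac{kc^2}{2A_3^2+1}.$$
This is false for large $k$. $\square$

\sect{4. Rigid subgroups}

From here on $G$ is also torsion-free and sofic. Recall that two non-commuting elements of $G$ generate a non-amenable subgroup, that abelian subgroups are cyclic, and that commutation is transitive on $G\setminus\{1\}$.

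The formula $a\mapsto r(1,g)+ga$ defines an affine isometric action of $G$ on $\Hh$. The next statement is an analogue of the Margulis lemma for this action. It is essential that $\eta$ does not depend on the lengths of $g$ and $h$.

\st{Lemma 4.1.} For each $A$ there is $\eta>0$ with the following property. Suppose that $a\in\Hh$, $\|a\|\le A$, and that $g,h\in G$ do not commute and satisfy
$$\|r(1,g)+ga-a\|<\eta,\qquad\|r(1,h)+ha-a\|<\eta.\leqno(2)$$
Then $\Lambda(\langle g,h\rangle)$ lies in one class.

\gap{\it Proof.} Assume $\eta\le1$. Let ${\bf 1}_x$ be the indicator of $x\in G$. Define bounded equivariant operators $T:\ell^2(G)^2\to\Hh$ and $Q:\ell^2(G)^2\to\ell^2(G)$ by
$$T({\bf 1}_x,0)=r(x,xg),\quad T(0,{\bf 1}_x)=r(x,xh),$$
$$Q({\bf 1}_x,0)={\bf 1}_x-{\bf 1}_{xg},\quad Q(0,{\bf 1}_x)={\bf 1}_x-{\bf 1}_{xh}.$$
Since $\langle g,h\rangle$ is non-amenable, $Q^*$ is bounded below. So its image is closed and has dimension $1$, and $\ker Q$ has dimension $1$. Suppose that $T$ is injective. We estimate $\det T$ from both sides.

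\gap{\bf a)} {\it Lower bound.} Fix a finite presentation of $G$ with $m$ relators, and let $\partial:\ell^2(G)^m\to\ell^2(E)$ be the boundary operator of its Cayley complex. A cochain vanishing on all relator loops is a gradient, so the image of $\partial$ is dense in $\Hh^\perp$.

Paths from $1$ to $g$ and to $h$ define an operator $B:\ell^2(G)^2\to\ell^2(E)$ whose projection to $\Hh$ is $T$. The operator $(\partial,B)$ is given by a matrix over $\Z G$. With respect to $\ell^2(E)=\Hh^\perp\oplus\Hh$ it is block triangular, with diagonal blocks $\partial$ and $T$. By Lemmas 1.2 and 1.3,
$$\det T\ge(\det\partial)^{-1}\ge\max\{1,\|\partial\|\}^{-m}.\leqno(3)$$

{\bf b)} {\it Upper bound.} Perturbing $a$ slightly, we may assume that it is the projection of a finitely supported vector, that $\|a\|\le A+1$, and that (2) still holds. Then ${\bf 1}_x\mapsto xa$ defines a bounded equivariant operator $J:\ell^2(G)\to\Hh$, and (2) gives
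$$\|T-JQ\|_2^2\le2\eta^2,\qquad\|T\|_2^2\le2(2A+3)^2.$$
Let $S$ act as $\eta^{-1}$ on $\ker Q$ and as the identity on its orthogonal complement. Then $\det S=\eta^{-1}$. Since $T=T-JQ$ on $\ker Q$, we have $\|TS\|_2^2\le2+2(2A+3)^2$. The operator $TS$ is injective and its domain has dimension $2$, so Jensen's inequality gives $\det(TS)\le\frac12\|TS\|_2^2$. By Lemma 1.2,
$$\det T\le\eta\bigl(1+(2A+3)^2\bigr).\leqno(4)$$

Choose $\eta$ so small that (3) and (4) are incompatible. Then $T$ is not injective. Its rank is the difference of the ranks of $(\partial,B)$ and $\partial$, which is an integer by Lemma 1.4. So the rank of $T$, and hence of $T^*$, is at most $1$.

For $f$ of finite energy, $T^*\nabla f=\bigl(f(xg)-f(x),\,f(xh)-f(x)\bigr)_{x\in G}$. In particular $T^*\nabla\varphi=-Q^*\varphi$ for $\varphi\in\ell^2(G)$. Thus the image of $T^*$ contains the image of $Q^*$, which is closed and of dimension $1$. The two images therefore coincide.

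Consequently, for each $f\in\B$ there is $\varphi\in\ell^2(G)$ with $T^*\nabla(f-\varphi)=0$. Then $f-\varphi$ is constant on $\langle g,h\rangle$, and so $f$ is constant on the limit set of this subgroup. $\square$

\st{Lemma 4.2.} The stabilizer of a non-trivial class $C$ is a quasiconvex subgroup with limit set $C$. There are finitely many $G$-orbits of non-trivial classes.

\gap{\it Proof.} Let $W(C)$ be the set of vertices on geodesic lines with both ends in $C$. This set is quasiconvex, and it accumulates exactly on $C$. By Remark 1 and Lemma 2.3, the vectors $r(1,w^{-1}C)$, for all non-trivial classes $C$ and all $w\in W(C)$, form a precompact set. Let $A$ bound their norms and let $\eta$ be given by Lemma 4.1. Partition the set into $N_1<\infty$ parts of diameter less than $\eta$ in $\Hh$. The part containing $r(1,w^{-1}C)$ will be called the {\it type} of $w\in W(C)$.

Fix $C$; after a translation, $1\in W(C)$. The vector $r(x,gC)-r(x,C)$ does not depend on $x$. Let $\Sigma$ be the set of all $g\in G$ for which its norm is less than $\eta$. With $a=r(1,C)$ we have
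$$r(1,gC)-r(1,C)=r(1,g)+ga-a,$$
so Lemma 4.1 applies to any two non-commuting elements of $\Sigma$.

If $w,w'\in W(C)$ have the same type, then $g=w'w^{-1}$ belongs to $\Sigma$, because
$$r(w',gC)-r(w',C)=w'\bigl(r(1,w^{-1}C)-r(1,w'^{-1}C)\bigr).$$
Hence $W(C)$ is contained in finitely many orbits of $\langle\Sigma\rangle$, and
$$C\subseteq\Lambda(\langle\Sigma\rangle).\leqno(5)$$
Since $C$ is connected and non-trivial, it is infinite. So $\langle\Sigma\rangle$ is not cyclic, and $\Sigma$ contains non-commuting elements $g,h$. Let $C'$ be the class containing $\Lambda(\langle g,h\rangle)$.

Any $k\in\Sigma\setminus\{1\}$ fails to commute with one of $g,h$, say with $g$. The class containing $\Lambda(\langle g,k\rangle)$ contains the fixed points of $g$, so it is $C'$. As $k$ fixes a point of $C'$, we get $kC'=C'$. Thus $C'$ is an infinite closed set invariant under $\langle\Sigma\rangle$, and so it contains $\Lambda(\langle\Sigma\rangle)$. By (5), $C'=C$.

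It follows that the stabilizer $P$ of $C$ contains $\Sigma$ and has finitely many orbits on $W(C)$. Therefore $P$ is quasiconvex and $\Lambda(P)=C$.

Finally, among $N_1+1$ consecutive vertices of a line with ends in $C$, two vertices $w,w'$ have the same type. Then $w^{-1}w'$ is a non-trivial element of length at most $N_1$ stabilizing $w^{-1}C$, and its fixed points lie in this class. So $C$ is a translate of one of finitely many classes. $\square$

\st{Lemma 4.3.} The stabilizer $P$ of a non-trivial class $C$ is rigid.

\gap{\it Proof.} By Lemma 4.2, $P$ is a non-elementary hyperbolic group with boundary $C$. Suppose that $\bb(P)>0$. Lemma 2.4(a), applied to $P$, gives a function $\varphi$ of finite energy on $P$ with a continuous extension that is not constant on $C$. We construct $f\in{\cal C}$ with the same values on $C$, contrary to Lemma 2.3.

Let $\pi:G\to P$ be a $P$-equivariant nearest point projection. Since $P$ is quasiconvex, $\pi$ is coarsely Lipschitz, and $\pi(x)\to\xi$ whenever $x\to\xi\in C$. Also, a subset of $G$ has bounded projection if and only if its closure misses $C$. By Remark 2 there is $\psi\in\B$, $0\le\psi\le1$, equal to $1$ on $\pi^{-1}(1)$ and to $0$ near $C$. Put
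$$f(x)=\frac{\sum_{\gamma\in P}\varphi(\gamma)\,\psi(\gamma^{-1}x)}{\sum_{\gamma\in P}\psi(\gamma^{-1}x)}.$$
The denominator is at least $1$, and only elements $\gamma$ within a bounded distance of $\pi(x)$ contribute. So $f(x)\to\varphi(\xi)$ as $x\to\xi\in C$. Near any other boundary point only finitely many $\gamma$ contribute, so $f$ has a limit there too. Hence $f$ extends continuously to $\bar\Gamma$.

The elements $\gamma$ contributing at the two ends of an edge $e$ are within a fixed distance $R$ of each other. Let $\omega(\gamma)$ be the oscillation of $\varphi$ on the $R$-ball around $\gamma$ in $P$; then $\sum_\gamma\omega(\gamma)^2<\infty$. Subtracting a constant from $\varphi$ does not change $\nabla f$, so for some constant $A_4$ and all edges $e$,
$$|\nabla f(e)|^2\le A_4\sum_{\gamma\in P}\omega(\gamma)^2\,|\nabla\psi(\gamma^{-1}e)|^2.$$
Summing over $e$ gives $\|\nabla f\|^2\le A_4\|\nabla\psi\|^2\sum_\gamma\omega(\gamma)^2<\infty$. $\square$

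\gap{\it Proof} of Theorem 1. By Lemma 2.4(b), the limit set of a rigid subgroup $F$ lies in one class, and $F$ stabilizes this class. It stabilizes no other non-trivial class, since that class would also contain $\Lambda(F)$. In view of Lemma 4.3, the maximal rigid subgroups are exactly the stabilizers of the non-trivial classes, and $F$ lies in only one of them.

By Lemma 4.2 these subgroups are quasiconvex and form finitely many conjugacy classes. They are one-ended because the classes are connected. A non-trivial element stabilizes at most one non-trivial class, namely the one containing its fixed points. So $\Pp$ is a malnormal family, and Lemma 1.6(a) completes the proof of (a).

If $\Pp=\{G\}$, part (b) is trivial. Otherwise $M$ is the Bowditch boundary of $(G,\Pp)$ by Lemma 1.6(a), and (b) follows from Theorem 3 and Lemma 1.6(b). $\square$

\gap{\it Proof} of Corollary 1. Necessity follows from [29]. Sufficiency follows from Theorem 1(b) and Lemma 1.6(c), because a finitely generated subgroup of $G$ is quasiconvex if and only if it is undistorted [22; Lemma 1.6]. $\square$

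\gap{\it Proof} of Corollary 2. All three properties pass to quasiconvex subgroups. Conversely, let $H,H'\le G$ be finitely generated. By Theorem 1(b) and Lemma 1.6(c), their intersections with maximal rigid subgroups are finitely generated.

If each $P_i$ is locally quasiconvex, Corollary 1 shows that $H$ is quasiconvex. If each $P_i$ is coherent, then $H$ is hyperbolic relative to finitely many finitely presented subgroups, so it is finitely presented. If each $P_i$ is Howson, then $H\cap H'$ is hyperbolic relative to finitely many finitely generated subgroups $(H\cap P)\cap(H'\cap P)$, so it is finitely generated. $\square$

\sect{5. Dimension of the pair}

\st{Lemma 5.1.} The space $M$ has topological dimension at most $1$.

\gap{\it Proof.} Every continuous map $M\to\R^2$ is a uniform limit of maps $(f_1,f_2)$ with $f_1,f_2\in\B$. For each $m$, the closures of the shadows ${\cal O}_0(w)$, $|w|=m$, cover $\partial G$. So the area of the image of $(f_1,f_2)$ is at most
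$$\sum_{|w|=m}\osc\bigl(f_1,{\cal O}_0(w)\bigr)\osc\bigl(f_2,{\cal O}_0(w)\bigr),$$
which tends to $0$. Hence no continuous map $M\to\R^2$ has a stable value, and $\dim M\le1$ by [17; Ch. VI]. $\square$

\gap{\it Proof} of Theorem 2. Take Rips complexes $Y_i$ of $P_i$ and $X_0$ of $G$ with large parameters, such that the inclusions $P_i\to G$ extend to simplicial maps. Let $X$ be the mapping cylinder of
$$Y=\bigsqcup_iG\times_{P_i}Y_i\longrightarrow X_0.$$
The group $G$ acts freely and cocompactly on $X$, and the pair $(X,Y)$ computes the cohomology of $(G,\Pp)$. The vertices of $Y$ are the pairs $(x,i)$, $x\in G$.

By [3], the compactifications $X_0\cup\partial G$ and $Y_i\cup\partial P_i$ are contractible, and hence so is $X\cup\partial G$. The closures of the components of $Y$ in $X\cup\partial G$ are pairwise disjoint, and they form a null family because the $P_i$ are quasiconvex. Shrinking each of them to a point gives a compact metrizable space $\hat X\supset M$ with $\hat X\setminus M=X\setminus Y$. It is \v Cech acyclic by the Vietoris--Begle theorem.

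Let $C^*$ be the complex of finitely supported integral cochains on $X$ that vanish on $Y$. For $k\ge2$ we obtain
$$H^k(C^*)\cong\check H^k(\hat X,M)\cong\check H^{k-1}(M).\leqno(6)$$
By Lemma 5.1 this group is zero for $k\ge3$. Since $C^*$ is a finite complex of finitely generated free $\Z G$-modules, it splits as the sum of a contractible complex and the complex $C^0\to C^1\to Z^2$, where $Z^2$ is the module of $2$-cocycles. Hence the cohomology of the pair vanishes in degrees $k\ge3$ for all coefficients. It also follows that the linear span of $Z^2$ is dense in the space of square-summable relative $2$-cocycles.

We claim that each element of $Z^2$ is the coboundary of a square-summable cochain vanishing on $Y$. By (6), its cohomology class corresponds to a homotopy class of maps $M\to\R^2\setminus\{0\}$. Represent the latter by $F=(f_1,f_2)$, where $f_1,f_2\in\B$ and $|F|>1$ on $\partial G$. Define $U:X\to\R^2$ on vertices by
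$$U(x)=F(x),\qquad U(x,i)=F\bigl(x\Lambda(P_i)\bigr),$$
and extend it over each cell with values in the convex hull of its values at the vertices. Then $U$ is constant on each component of $Y$.

The vertex $x$ is at a bounded distance from a line with both ends in $x\Lambda(P_i)$. By $1^\circ$, for a fixed large $\Delta$ one of these ends lies in the closure of ${\cal O}_\Delta(x)$. Therefore $\sum_x|U(x)-U(x,i)|^2<\infty$. So the increments of $U$ along the edges of $X$ are square-summable, and $U$ defines a continuous map on $\hat X$ extending $F|_M$.

We have $|U|>1$ on $Y$ and on all but finitely many cells of $X$. After a perturbation on these cells, away from $Y$, the map $U$ has no zeros on the $1$-skeleton. Let $\beta(e)$ be the variation of the argument of $U$ along the edge $e$, divided by $2\pi$. Then $\beta$ is square-summable and vanishes on $Y$. Its coboundary assigns to each $2$-cell the winding number of $U$ on its boundary, so it represents the class corresponding to $F$ under (6). The claim is proved.

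Thus the $L^2$-Betti numbers of $(X,Y)$ vanish in all degrees $k\ge2$. The exact sequence of the pair gives $b_k^{(2)}(G)=\sum_ib_k^{(2)}(P_i)$ for $k\ge2$. The groups $G$ and $P_i$ are infinite and $\bb(P_i)=0$, so taking alternating sums yields $\chi(G)=-\bb(G)+\sum_i\chi(P_i)$. $\square$

\gap{\it Proof} of Corollary 3. We may assume that $G$ is not cyclic. By Theorem 1(a), $G$ has no rigid subgroups, so $\Pp$ is empty. Theorems 1(b) and 2 give the first two claims.

A non-cyclic finitely generated subgroup $H$ is again a torsion-free sofic hyperbolic group without rigid subgroups. Theorem 2 gives $\chi(H)=-\bb(H)<0$. Since $H$ has dimension at most $2$, its ordinary first Betti number is at least $1-\chi(H)>0$. $\square$

\gap{\it Proof} of Corollary 4. If $\Pp$ is not empty, then $P_1$ is one-ended, quasiconvex, malnormal and proper, so it has infinite index and we are done.

Otherwise, by Corollary 3, $G$ is locally quasiconvex and maps onto $\Z$. By [4], $G$ is an HNN-extension with finitely generated base and associated subgroups, all lying in the kernel of this map. If the base is not free, one of its free factors is the required subgroup. If it is free, then $G$ has a quasiconvex hierarchy, so it has a compact special subgroup $G_0$ of finite index [32; Theorem 13.3]. By [31], either $G_0$ has a one-ended quasiconvex subgroup of infinite index, or $G_0$ is a surface group. In the latter case the torsion-free group $G$ is a surface group too. $\square$

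\end{document}
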